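\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\p{\partial}
\def\C{\mathcal C}
\def\Ric{\operatorname{Ric}}
\def\Scal{\operatorname{Scal}}
\def\Vol{\operatorname{Vol}}
\def\inj{\operatorname{inj}}
\def\av{\operatorname{av}}
\def\tr{\operatorname{tr}}
\def\I{\operatorname{I}}
\numberwithin{equation}{section}
\begin{document}

\title{Finiteness of manifolds with pointwise pinched curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ricci flow carries every closed manifold of dimension
$n\ge3$ with pointwise $\delta$-pinched positive sectional curvature to a
bi-Lipschitz close one which is globally $\delta_*(n,\delta)$-pinched. Here
$\delta>0$ is arbitrary. It follows that the finiteness theorems of Cheeger
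and Weinstein, of Petrunin and Tuschmann, and of Fang and Rong hold under
pointwise pinching. In particular, in each even dimension there are only
finitely many diffeomorphism types of closed pointwise $\delta$-pinched
manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a connected Riemannian manifold of dimension $n\ge3$.
We write $R$ for its curvature operator, $|R|$ for the Hilbert--Schmidt norm,
$\I$ for the identity of $\wedge^2TM$ and $K$ for the sectional curvature.
For $0<\delta<1$ put
$$
\C_\delta=\{R\ |\ K(\pi)\ge\delta K(\pi')\mbox{ for all planes }\pi,\pi'\}.
$$
This is a closed convex $O(n)$-invariant cone with $\I$ in its interior. A
metric with $K>0$ is {\it pointwise $\delta$-pinched} if $R\in\C_\delta$ at
every point, and {\it globally $\delta$-pinched} if
$\inf_MK\ge\delta\sup_MK$. Let $G=\frac12\Scal\,g-\Ric$. For a unit vector
$v$, the number $G(v,v)$ is a sum of sectional curvatures of planes in
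$v^\perp$. So there is $c=c(n,\delta)>0$ such that on $\C_\delta$
\begin{equation}\label{alg}
K\ge c\Scal,\qquad \Ric\ge c\Scal\,g,\qquad G\ge c\Scal\,g,\qquad
\Scal\ge c|R|.
\end{equation}
We denote by $\av_{x,r}(w)$ the mean value of $w$ on $B(x,r)$, and set
$\Theta(x,r)=r^2\av_{x,r}(\Scal)$.

In \cite{NW}, Ni and Wu proved that {\it a complete manifold whose curvature
operator is bounded, positive and pointwise pinched is compact}. Their idea
is to place the pinching condition inside a larger cone, taken from
B\"ohm and Wilking \cite{BW}, which the Ricci flow does not leave. The limit
solutions then have pinched Ricci curvature, and this is impossible for the
expanding and steady solitons which arise.

In this note we apply the same scheme to another problem, namely whether
pointwise pinching makes the {\it class} of closed manifolds satisfying it
compact, as global pinching does in even dimensions. We prove in Theorem
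\ref{main} that {\it every closed pointwise $\delta$-pinched manifold is
bi-Lipschitz close to a globally $\delta_*(n,\delta)$-pinched one}, and deduce
the finiteness theorems. For small $\delta$ no suitable invariant cone is
available, since the flow can turn positive sectional curvature into mixed
Ricci curvature \cite{BW2}. We therefore use the two steps of \cite{NW} in the
opposite order. A linearized form of the nonexistence of pinched expanders
bounds the time integral of the curvature, and this bound keeps the solution
in a slightly larger cone for as long as we need.

\section{An approximate maximum principle}

In this section $g(t)$ is a complete solution to the Ricci flow with bounded
curvature on compact time intervals, and $m(t)=\sup_M|R|(\cdot,t)$. For a
bounded continuous function $w$, let $P_tw$ be the bounded solution of
$\p_t-\Delta_{g(t)}$ with initial value $w$. Recall from \cite{H} that
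$(\p_t-\Delta)R=2(R^2+R^\#)$ in an evolving orthonormal frame. We fix
$0<\delta'<\delta<1$.

\begin{lemma}\label{mp}
There is $\beta=\beta(n,\delta,\delta')\in(0,1]$ with the following property.
Suppose that $\int_0^Tm\,dt\le\beta$, and that $R(0)+e\I\in\C_\delta$ for a
bounded continuous function $e\ge0$. Then on $[0,T]$
$$
|R|\le2P_t|R(0)|\qquad\mbox{and}\qquad R+2(P_te)\I\in\C_{\delta'}.
$$
\end{lemma}

\begin{proof}
Put $w=P_t|R(0)|$ and $R'=R+2(P_te)\I$. Since $(\p_t-\Delta)|R|\le Cm|R|$, we
have $|R|\le2w$ if $\beta$ is small. Let $a(t)=C_1\int_0^tm$ and $S=R'+aw\I$.
Then
$$
(\p_t-\Delta)S=2(R^2+R^\#)+C_1mw\I .
$$
The first term has norm at most $Cmw$, so the right side lies in $\C_\delta$
for large $C_1=C_1(n,\delta)$. The distance from $S$ to $\C_\delta$ is then a
bounded subsolution of the heat equation vanishing at $t=0$. Hence
$S\in\C_\delta$.

By (\ref{alg}) we have $|R|\le C_2\Scal(R')$ at $t=0$. As $\Scal(R')$ is a
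supersolution of the heat equation,
$w\le C_2\Scal(R')\le C_2n^2K_{\max}(S)$ for all $t$. If
$C_1C_2n^2\beta\le\delta-\delta'$, it follows that
$$
K_{\min}(R')=K_{\min}(S)-aw\ge\delta'K_{\max}(S)\ge\delta'K_{\max}(R').
\qedhere
$$
\end{proof}

The next lemma plays the role of the nonexistence of pinched expanding
solitons in \cite{NW}. It says that small pinched curvature cannot keep
decaying at the rate $1/t$.

\begin{lemma}\label{decay}
There is $L=L(n,\delta')\ge4$ with the following property. Suppose that
$0<\alpha\le1/L$, and that $tm(t)\le\alpha$ and
$R+\frac{\alpha}{Lt}\I\in\C_{\delta'}$ for $0<t\le L$. Then
$m(1)\le\alpha/2$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $g_i$ satisfying the hypotheses with
$L_i\to\infty$ and $\alpha_i\le1/L_i$, and points with
$|R|(x_i,1)>\alpha_i/2$. Shi's estimates \cite{Sh} on $[t/2,t]$ give
$|\nabla^kR|\le C_k\alpha_it^{-1-k/2}$. Pull $g_i(t)$ back by the exponential
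map of $g_i(1)$ at $x_i$, on the ball of radius $\alpha_i^{-1/2}$. These
metrics converge smoothly on compact subsets of $\R^n\times(0,\infty)$ to the
static Euclidean metric. Along a subsequence $R/\alpha_i$ converges smoothly
to a field with values in $\C_{\delta'}$ which is nonzero at $(0,1)$.

Let $h$ be the Ricci contraction of this field and $u=\tr h$. Then $h$ solves
the Euclidean heat equation. By (\ref{alg}) and the contracted Bianchi
identity,
$$
h_{jk}\ge cu\,\delta_{jk},\qquad 0\le u\le C/t,\qquad u(0,1)>0,\qquad
\Delta u=2\p_j\p_kh_{jk}.
$$
Fix $0<s<t$. Let $\tau=t-s$, let $\Gamma$ be the Euclidean heat kernel at
time $\tau$, and put
$$
X=\int_{\R^n}\frac{|y|^2}{4\tau^2}\,u(y,s)\Gamma(y)\,dy\ge0.
$$
We have $h(t)=\Gamma*h(s)$ and
$\p_j\p_k\Gamma=\big(\frac{y_jy_k}{4\tau^2}-\frac{\delta_{jk}}{2\tau}\big)\Gamma$.
Computing $\p_tu$ at $(0,t)$ first as $\Delta u$ and then as
$2\p_j\p_kh_{jk}$, we get
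$$
\p_tu=X-\frac{n}{2\tau}u,\qquad \p_tu\ge2cX-\frac1\tau u.
$$
Together these give $X\ge\frac{n-2}{2\tau}u$. Hence
$\p_tu\ge(\eta-1)u/\tau$ with $\eta=c(n-2)>0$. Letting $s\to0$ we see that
$t^{1-\eta}u(0,t)$ is nondecreasing. This contradicts $u(0,1)>0$ and
$u\le C/t$.
\end{proof}

\begin{corollary}\label{sum}
Suppose that $0<\alpha\le1/L$, and that $tm(t)\le\alpha$ and
$R+\frac{\alpha}{L\sqrt{tT}}\I\in\C_{\delta'}$ for $0<t\le T$. Then
$\int_0^Tm\,dt\le2\alpha\log L$.
\end{corollary}

\begin{proof}
On $(0,TL^{-k}]$ we have
$\frac{\alpha}{L\sqrt{tT}}\le\frac{2^{-k}\alpha}{Lt}$. Suppose that
$tm\le2^{-k}\alpha$ on this interval. Rescaling any $t\le TL^{-k-1}$ to $1$,
Lemma \ref{decay} gives $tm(t)\le2^{-k-1}\alpha$. So the bound holds for all
$k$, and $\int_0^Tm\,dt\le\sum_k2^{-k}\alpha\log L$.
\end{proof}

We draw two consequences. In the first, all constants depend only on
$n,\delta,\delta'$ and $\e$.

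\begin{proposition}\label{closed}
Let $0<\e<1$. There are constants $C_k$ and a function $\kappa(r)>0$ such
that the following holds. If $(M,g_0)$ is closed and pointwise
$\delta$-pinched, then for some $T>0$ the Ricci flow from $g_0$ is pointwise
$\delta'$-pinched on $[0,T]$, and $(1-\e)g_0\le g(T)\le g_0$. Moreover there
is $p\in M$ such that $\bar g=g(T)/T$ satisfies
\begin{equation}\label{bounds}
K\le1,\qquad|\nabla^kR|\le C_k,\qquad K\ge\kappa(r)\ \mbox{ on }B(p,r)
\mbox{ for all }r>0.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\beta'\le\beta$ so small that $\int_0^tm\le\beta'$ implies
$g(t)\ge(1-\e)g_0$. Choose $\alpha\le1/L$ with $2\alpha\log L<\beta'$. Since
$\Scal>0$, the function $m$ blows up in finite time. So there is a first time
$T$ at which $Tm(T)=\alpha$ or $\int_0^Tm=\beta'$. Lemma \ref{mp} with $e=0$
gives $R\in\C_{\delta'}$ on $[0,T]$. In particular $g(t)$ decreases.
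Corollary \ref{sum} excludes $\int_0^Tm=\beta'$, so $Tm(T)=\alpha$.

Rescale so that $T=1$, and pick $p$ with $|R|(p,1)=\alpha$. Shi's estimates
bound the derivatives of $R$ on $[\frac12,1]$. They also give
$\Scal(p,1-\sigma)\ge c\alpha/2$ for a uniform $\sigma\in(0,\frac14)$. The
positive function $\Scal$ solves the heat equation with the bounded potential
$2|\Ric|^2/\Scal$. Pulled back by the exponential maps of $g(1)$ to unit
balls, this equation has uniformly controlled coefficients on $[\frac12,1]$.
The parabolic Harnack inequality, applied along a chain of such balls, bounds
$\Scal(x,1)$ from below in terms of $d(p,x)$. Now use (\ref{alg}).
\end{proof}

The second consequence allows an error in the pinching. Estimating such an
error by the heat kernel, one dyadic time interval at a time, is an idea of
Bamler, Cabezas-Rivas and Wilking \cite{BCW}.

\begin{proposition}\label{smooth}
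There is $b=b(n,\delta,C_0)>0$ with the following property. Let $(M,g_0)$ be
complete with bounded curvature, and let $R+e\I\in\C_\delta$ for a bounded
continuous $e\ge0$. Assume that for all $x\in M$ and $r\le1$
$$
\Vol B(x,2r)\le C_0\Vol B(x,r),\qquad r^2\av_{x,r}(|R|)\le b,\qquad
r\av_{x,r}(e)\le b.
$$
Then $g_0$ is $C(n)$-bi-Lipschitz to a metric with $|K|\le1$.
\end{proposition}

\begin{proof}
Take $\delta'=\delta/2$ and let $g(t)$ be the solution of \cite{Sh}. Consider
any $T\le1$ such that $tm\le1$ on $[0,T]$ and $\int_0^Tm\le\beta$. On $[0,T]$
the metrics are $C(n)$-bi-Lipschitz to $g_0$, which we use to measure balls
and distances. We claim that for bounded continuous $w\ge0$ and $0<t\le T$,
\begin{equation}\label{heat}
\sup_MP_tw\le C_3\sup_x\av_{x,\sqrt t}(w),\qquad C_3=C_3(n,C_0).
\end{equation}
On $[s/2,s]$ the curvature and its derivatives are bounded at the scale
$\sqrt s$. By \cite[Section 5]{CTY}, which needs no injectivity radius bound,
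the heat kernel satisfies
\begin{equation}\label{gauss}
H(x,s;y,s/2)\le\frac{C}{\Vol B(y,\sqrt s)}
\exp\Big(-\frac{d^2(x,y)}{Cs}\Big).
\end{equation}
Fix $x_0$ and let $\psi=\exp(-\lambda d(x_0,\cdot)/\sqrt t)$. For large
$\lambda=\lambda(C_0)$ the doubling property gives
$$
\int\psi w\,dv_0\le C\Vol B(x_0,\sqrt t)\,\sup_x\av_{x,\sqrt t}(w).
$$
Since $\p_t\,dv=-\Scal\,dv$, the integral of $H(\cdot,s;y,s/2)$ is at most
$\exp(C\int_{s/2}^sm)$. Together with (\ref{gauss}) this shows, for $s\le t$,
$$
\int H(x,s;y,s/2)\psi(x)\,dv_s(x)\le
\psi(y)\Big(\exp\Big(C\int_{s/2}^sm\Big)+C\sqrt{s/t}\Big).
$$
The product of these factors over $s=2^{-k}t$, $k\ge1$, is uniformly bounded.
Hence $\int\psi P_{t/2}w\,dv_{t/2}\le C\int\psi w\,dv_0$. Finally
(\ref{gauss}) gives $H(x_0,t;y,t/2)\le C\psi(y)/\Vol B(x_0,\sqrt t)$, and
(\ref{heat}) follows.

By Lemma \ref{mp} and (\ref{heat}) we have $tm\le2C_3b$ and
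$R+2C_3bt^{-1/2}\I\in\C_{\delta'}$. For small $b$, Corollary \ref{sum}
applies with $\alpha=2C_3Lb$, and we get $tm\le\frac12$ and
$\int_0^Tm\le\frac\beta2$. By continuity the solution exists on $[0,1]$ with
these bounds. The metric $g(1)$ is the one we want.
\end{proof}

\section{Averages of the scalar curvature}

It remains to bound the diameter of the metric $\bar g$ in Proposition
\ref{closed}. This concerns scales which the flow has not reached, so we need
estimates for a fixed metric. They come from the fact that $G$ is divergence
free and, by (\ref{alg}), comparable to $\Scal\,g$. The first lemma is a
version of the reverse H\"older inequality of Fabes and Stroock \cite{FS}.
Its proof by optimal transport follows Serre \cite{Se}.

\begin{lemma}\label{spread}
There are $\e_0\in(0,\frac14)$ and $c_1>0$, depending only on $n$ and
$\delta$, with the following property. Let $M$ be complete with
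$R\in\C_\delta$, let $B=B(x,1)$, and let $\Omega\subset B$ satisfy
$\Vol\Omega\ge(1-\e_0)\Vol B$. Let $\Psi:\Omega\to B(x,1+4\e_0)$ be
measurable, with $\Psi_*(dv|_\Omega)\le(1-2\e_0)^{-2n}dv$. Then
$$
\int_\Omega\Scal\circ\Psi\,dv\ge c_1\int_B\Scal\,dv.
$$
\end{lemma}

\begin{proof}
Write $\mu=\Scal\,dv$ and $q=d^2(x,\cdot)$. Since $K\ge0$, we have
$\nabla^2q\le2g$ in the sense of distributions. Also
$\tr G=\frac{n-2}{2}\Scal$. For $k\ge3$ we obtain
$$
0=\int\langle G,\nabla^2(9-q)_+^k\rangle\ge
k\int(9-q)_+^{k-2}\big(4c(k-1)q-9(n-2)\big)\,d\mu.
$$
For large $k$ the last bracket is at least $1$ where $q\ge1$. Hence
$\mu(B(x,2))\le C\mu(B)$.

We may assume that $\mu(B)>0$. Let $E$ be the subset of $B$ on which
$\Scal\ge\frac12\av_{x,1}(\Scal)$. Then $\mu(E)\ge\frac12\mu(B)$. The optimal
map from the normalized volume of $E$ to that of $B$ has the form
$\exp(\nabla\varphi)$, where $\varphi$ is a supremum of functions
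${\rm const}-\frac12d^2(z,\cdot)$ with $z\in\bar B$. Thus $g+\nabla^2\varphi$
is a nonnegative measure, and $|\nabla\varphi|\le3$ on $B(x,2)$. By
\cite[Section 4]{CMS}, at almost every $y\in E$, with image $z$,
$$
\frac{\Vol B}{\Vol E}=\det(d\exp_y)_{\nabla\varphi}\cdot
\det\big(\tfrac12\nabla^2d^2(z,\cdot)+\nabla^2\varphi\big),
$$
and the last matrix is nonnegative. As $K\ge0$, the right side is at most
$\det(g+\nabla^2\varphi)$. Let $\chi\ge0$ be a $1$-Lipschitz function equal
to $1$ on $B$ and to $0$ outside $B(x,2)$. The arithmetic-geometric mean
inequality gives
$$
cn\Big(\frac{\Vol B}{\Vol E}\Big)^{1/n}\mu(E)\le
\int\chi\langle G,g+\nabla^2\varphi\rangle
=\int\big(\chi\tr G-G(\nabla\chi,\nabla\varphi)\big)dv\le C\mu(B).
$$
So $\Vol E\ge\theta\Vol B$ with $\theta=\theta(n,\delta)>0$. By volume
comparison,
$$
\frac{\Vol\Psi^{-1}(E)}{\Vol B}\ge
1-\e_0-(1-2\e_0)^{-2n}\big((1+4\e_0)^n-\theta\big)\ge\frac\theta2
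$$
if $\e_0$ is small. We may take $c_1=\theta/4$.
\end{proof}

\begin{lemma}\label{small}
Let $(M_i,x_i)$ be complete $n$-manifolds with $R\in\C_\delta$ which converge
to $(X,o)$ in the pointed Gromov--Hausdorff sense. Assume that $X$ contains a
line, or that $X$ is a metric cone of dimension at least two with vertex $o$.
Then $\Theta(x_i,1)\to0$.
\end{lemma}

\begin{proof}
We may pass to subsequences. Let $B_i=B(x_i,1)$. It suffices to find
$\Omega_i$ and $\Psi_i$ as in Lemma \ref{spread} with
$\int_{\Omega_i}\Scal\circ\Psi_i=o(\Vol B_i)$.

Suppose first that $X$ contains a line. By the splitting theorem there are
points $z_i^\pm$ with $d(x_i,z_i^\pm)\to\infty$ such that the functions
$b_i^\pm=d(z_i^\pm,\cdot)-d(z_i^\pm,x_i)$ satisfy $b_i^++b_i^-\to0$ uniformly
on $B(x_i,2)$. Let $\gamma_y$ be the unit speed minimal geodesic from $y$ to
$z_i^+$. By the Riccati equation, as distributions on $B(x_i,2)$,
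$$
\Delta b_i^-\le o(1),\qquad
\Delta b_i^+\le o(1)-\int_0^1\Ric(\gamma_y',\gamma_y')\,ds.
$$
Add these and test with a cutoff function of \cite{CC}, which equals $1$ on
$B_i$, is supported in $B(x_i,2)$, and has bounded Laplacian. We get
$\int_{B_i}\int_0^1\Scal(\gamma_y(s))\,ds\,dy=o(\Vol B_i)$. Now take
$\Omega_i=B_i$ and $\Psi_i(y)=\gamma_y(s_i)$ for a suitable $s_i\le\e_0$. By
volume comparison the image measure has density at most $1+o(1)$.

Suppose next that $X$ is a cone of dimension at least two. We may assume that
the measures $dv/\Vol B_i$ converge to a measure $\nu$, which has no atoms.
For $z\in X$ with $d(o,z)=\frac12$, let $Z$ be the closed set of those $y$
for which the comparison triangle of $o,y,z$ is degenerate. It consists of
the ray through $z$ and at most one opposite ray. As $z$ runs through a short
arc these sets meet only at $o$. So we can fix $z$ with $\nu(Z)=0$. Choose
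$z_i\to z$, and choose $\Omega_i\subset B_i$ with
$\Vol\Omega_i\ge(1-\e_0)\Vol B_i$ whose limit points avoid $Z$.

For $y\in\Omega_i$ let $c_y:[0,1]\to M_i$ be a minimal geodesic from $y$ to
$z_i$, of length $\ell$. Let $\sigma_{y,t}:[0,1]\to M_i$ be a minimal
geodesic from $c_y(t)$ to $x_i$, and put $F(t)=\frac12d^2(x_i,c_y(t))$. Apply
the second variation of energy along $\sigma_{y,t}$ to $(1-s)$ times the
parallel translate of $c_y'(t)$. It shows that $\ell^2-F''$ is a nonnegative
measure, and that for almost every $t$
\begin{equation}\label{second}
\ell^2-F''\ge c\big(2\ell^2F-(F')^2\big)
\int_0^1(1-s)^2\Scal(\sigma_{y,t}(s))\,ds.
\end{equation}
Along any sequence $y_i\in\Omega_i$ the geodesics $c_{y_i}$ subconverge to a
geodesic of the cone. For the limit, $F''=\ell^2$, and $2\ell^2F-(F')^2$ is a
positive constant because the limit triangle is nondegenerate. So the concave
functions $F-\frac12\ell^2t^2$ converge to an affine function, and their
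derivatives converge uniformly on $[\e_0,2\e_0]$. Integrating (\ref{second})
we conclude that
$$
\sup_{y\in\Omega_i}\int_{\e_0}^{2\e_0}\int_0^{\e_0}
\Scal(\sigma_{y,t}(s))\,ds\,dt\to0.
$$
Take $\Psi_i(y)=\sigma_{y,t_i}(s_i)$ for a suitable $(s_i,t_i)$ in this
rectangle. Its image lies in $B(x_i,1+4\e_0)$. It is a composition of two
geodesic contractions with ratios at least $1-2\e_0$, so volume comparison
gives the required density bound.
\end{proof}

\section{Noncompact limits}

In this section $(N,g)$ is complete and noncompact with $K>0$. By Greene and
Wu \cite[Theorem 1]{GW}, it carries a smooth Lipschitz exhaustion function
$f$ with $\nabla^2f>0$. We normalize it so that $|\nabla f|\le1$ and
$\min f=f(o)=1$. By convexity there is $a>0$ such that
\begin{equation}\label{gw}
f\ge a\,d(o,\cdot),\qquad|\nabla f|\ge a\min\{1,\sqrt{f-1}\}.
\end{equation}

The next lemma is related to the gap theorems of Petrunin and Tuschmann
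\cite{PT2}, who assume pointwise decay, and of Chan and Lee \cite{CL}, who
assume nonnegative complex sectional curvature. We prove it by counting
geodesics, in the manner of Berger and Bott \cite{BB}.

\begin{lemma}\label{count}
$\Theta(o,r)$ does not tend to $0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $-\nabla f$. It does not increase lengths. By
(\ref{gw}) the trajectory of $x$ converges to $o$ and has length at most
$C(1+d(o,x))$. Let $r\ge1$ and $x\in B(o,r)$, and let $\gamma$ be a path of
length less than $r$ from $x$ to $y$. Follow the trajectory of $x$ up to time
$s$, then $\Phi_s\circ\gamma$, and then the trajectory of $y$ backwards. As
$s\to\infty$ this deforms $\gamma$ to a path depending only on $x$ and $y$.
So any two such paths are homotopic through paths of length less than $Ar$,
where $A\ge1$ depends only on $N$.

Let $n_k(y,r)$ be the number of geodesics from $x$ to $y$ of index $k$ and
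length less than $r$. For almost every $y$, Morse theory identifies the space
of paths of length less than $Ar$, up to homotopy, with a complex having
$n_k(y,Ar)$ cells of dimension $k$. We have just seen that $n_0(y,r)$ of its
vertices lie in one component. Hence
\begin{equation}\label{morse}
n_0(y,r)\le{\bf 1}_{B(x,r)}(y)+n_1(y,Ar).
\end{equation}

For $v\in T_xN$ let $\gamma(t)=\exp_x(tv)$, $0\le t\le1$. On vector fields
along $\gamma$ vanishing at the ends, let
$\lambda_1\ge\lambda_2\ge\dots\ge0$ be the eigenvalues of the form
$\int\langle R(\gamma'\wedge V),\gamma'\wedge V\rangle$ with respect to
$\int|V'|^2$. The index of $\gamma$ is the number of $\lambda_j>1$. The
Dirichlet Green function of $[0,1]$ equals $t(1-t)$ on the diagonal, so
$$
\tau(v):=\sum_j\lambda_j=\int_0^1t(1-t)\Ric(\gamma',\gamma')\,dt.
$$
The classical formula of Gel'fand and Yaglom \cite{GY}, applied to the Jacobi
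equation, reads
$$
J(v):=\det(d\exp_x)_v=\prod_j(1-\lambda_j).
$$
If $\tau(v)<1$, then the index is $0$ and $J(v)\ge1-\tau(v)$. If the index is
$1$, then $|J(v)|\le\lambda_1-1\le\tau(v)$. By the area formula,
$\int n_k(y,r)\,dy$ is the integral of $|J|$ over the vectors of index $k$
with $|v|<r$. So integrating (\ref{morse}) gives
$$
\omega_nr^n\le\Vol B(x,r)+2\int_{|v|<Ar}\tau(v)\,dv,
$$
where $\omega_n$ is the volume of the Euclidean unit ball.

Fix $\theta\in(0,1)$ and average over $x\in B(o,\theta r)$. The geodesic flow
preserves the Liouville measure. So the mean of the last integral is at most
$$
\frac{\omega_n(Ar)^{n+2}}{\Vol B(o,\theta r)}\int_{B(o,(A+1)r)}\Scal\,dv
\le C(n,A,\theta)\,r^n\,\Theta(o,(A+1)r).
$$
If $\Theta(o,r)\to0$, we obtain $\Vol B(o,(1+\theta)r)\ge(1-o(1))\omega_nr^n$
for every $\theta$. Then $N$ is flat by the equality case of volume
comparison, which contradicts $K>0$.
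\end{proof}

We can now exclude the limits that would arise if the diameter bound failed.

\begin{lemma}\label{open}
If $N$ has bounded curvature, then it is not pointwise $\delta$-pinched.
\end{lemma}

\begin{proof}
Suppose that it is. The rescalings $(N,r^{-2}g,o)$ converge as $r\to\infty$
to a metric cone. By Lemmas \ref{small} and \ref{count} this cone has
dimension one. It is not a line, since by Toponogov's theorem $N$ would then
contain a line. So it is the half-line $[0,\infty)$. Since $f$ is convex
along a ray, $f/r$ converges to a linear function $a's$ on this half-line,
and $a'>0$ by (\ref{gw}).

We first observe that
\begin{equation}\label{far}
\sup\{\Theta(x,r)\ |\ x\in N,\ r\le2\e f(x)\}\to0\qquad\mbox{as }\e\to0.
\end{equation}
Indeed, let $r_i/f(x_i)\to0$. If the $x_i$ stay bounded, then $r_i\to0$ and
$\Theta(x_i,r_i)\to0$. If $x_i\to\infty$, then $d(o,x_i)/r_i\to\infty$. By
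the usual splitting at infinity for $K\ge0$, every limit of
$(N,r_i^{-2}g,x_i)$ contains a line. So Lemma \ref{small} applies.

Choose smooth functions $\zeta_i$ with $\zeta_i(s)=s$ for $s\le i^2$,
constant for $s\ge2i^2$, and with $0\le\zeta_i'\le1$ and
$\zeta_i|\zeta_i''|\le C$. Put $\rho=\e\zeta_i(f)$ and
$\hat g_i=\rho^{-2}g$. This metric is complete with bounded curvature. The
formula for a conformal change gives, in orthonormal frames,
$$
|\hat R-\rho^2R|\le C\big(\rho|\nabla^2\rho|+|\nabla\rho|^2\big)
\le C(\e\rho\,\Delta f+\e^2).
$$
Thus $\hat R+e\I\in\C_\delta$, where $e$ is a fixed multiple of the middle
term. Since $|\nabla\rho|\le\e$, for small $\e$ a $\hat g_i$-ball of radius
$r\le2$ about $x$ lies between the $g$-balls of radii $\frac12\rho(x)r$ and
$2\rho(x)r$. Moreover $\av_{x,s}(\Delta f)\le C/s$ for the metric $g$,
because $\Delta f\ge0$ and $|\nabla f|\le1$. Hence for $r\le1$ the metric
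$\hat g_i$ is doubling with a dimensional constant, and satisfies
$$
r\av_{x,r}(e)\le C\e,\qquad
r^2\av_{x,r}(|\hat R|)\le C\,\Theta_g(x,2\rho(x)r)+C\e.
$$
By (\ref{far}) we can fix $\e$, independently of $i$, so that Proposition
\ref{smooth} applies. We obtain metrics $g_i'$ with $|K|\le1$ which are
uniformly bi-Lipschitz to $\hat g_i$.

Let $\Sigma_i=\{f=i\}$ and $x_i\in\Sigma_i$. Then $(N,\hat g_i,x_i)$
converges to $(0,\infty)$ with the metric $(\e a's)^{-2}ds^2$, which is a
line. The diameter of $\Sigma_i$ in $(N,\hat g_i)$ tends to zero, and its
distance from $o$ tends to infinity. Along a subsequence the same holds for
$g_i'$. We now apply Fukaya's fibration theorem (\cite{F}; see also
\cite[Section 2]{CFG}) to this collapse with bounded curvature. For large $i$
it gives an open set $U_i$, lying between the $g_i'$-balls of radii $1$ and
$3$ about $x_i$, which fibers over an interval with infranil fiber. In
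particular $U_i$ is aspherical, and
$\Sigma_i\subset U_i\subset N\setminus\{o\}$. But the only critical point of
$f$ is its nondegenerate minimum. So $\Sigma_i$ is a sphere generating
$\pi_{n-1}(N\setminus\{o\})=\mathbb Z$. As $n-1\ge2$, this is a
contradiction.
\end{proof}

\section{From pointwise to global pinching}

By Klingenberg's injectivity radius estimate \cite{Kl} and the work of
Weinstein \cite{W} and Cheeger \cite{Ch}, {\it in each even dimension there
are only finitely many diffeomorphism types of closed globally
$\delta$-pinched manifolds}. In odd dimensions this fails, because of the
lens spaces and the Aloff--Wallach spaces. Petrunin and Tuschmann \cite{PT}
and Fang and Rong \cite{FR} recovered it by proving that {\it a closed simply
connected $n$-manifold with finite $\pi_2$ and $\delta\le K\le1$ has
injectivity radius at least $i_0(n,\delta)>0$}. Rong \cite{Ro} showed that
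{\it the fundamental group of a closed globally $\delta$-pinched $n$-manifold
has a cyclic subgroup of index at most $w(n,\delta)$}.

The sphere theorem was extended to pointwise pinching by Ruh \cite{Ru} for
$\delta$ near $1$, and finally by Brendle and Schoen \cite{BS} for
$\delta>1/4$. The most general published form of the theorem of Ni and Wu
that we know of, due to Deruelle, Lee, Schulze, Simon and Topping
\cite{DLSST}, assumes PIC1 pinching. In all these cases the closed positively
curved examples are space forms. (See \cite{GLZ} for other recent work on
pointwise pinching.) We have not found in the literature any extension of the
finiteness theorems to pointwise pinching with general $\delta$. The
difficulty is that this condition gives no bound for
$\sup K\cdot{\rm diam}^2$. The following result removes it.

\begin{theorem}\label{main}
Let $n\ge3$, $0<\delta'<\delta<1$ and $0<\e<1$. There is
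$\delta_*=\delta_*(n,\delta,\delta',\e)>0$ with the following property. If
$(M^n,g_0)$ is closed and pointwise $\delta$-pinched, then for some $T>0$ the
Ricci flow $g(t)$ from $g_0$ satisfies:
\begin{enumerate}
\item $g(t)$ is pointwise $\delta'$-pinched for $0\le t\le T$;
\item $(1-\e)g_0\le g(T)\le g_0$;
\item $g(T)$ is globally $\delta_*$-pinched.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $T$ and $\bar g$ from Proposition \ref{closed}. It suffices to show that
${\rm diam}(M,\bar g)<D$ for a uniform $D$, since we may then put
$\delta_*=\kappa(D)$. Suppose instead that $(M_i,\bar g_i,p_i)$ are pointwise
$\delta'$-pinched, satisfy (\ref{bounds}), and have diameters tending to
infinity. We claim that $\inj(p_i)\ge1$ along a subsequence. Granting this,
a further subsequence converges smoothly to a complete noncompact manifold
with $0<K\le1$ and $R\in\C_{\delta'}$. This contradicts Lemma \ref{open}.

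The claim follows from an argument of Gromoll and Meyer \cite{GM}; compare
\cite{CKL}. We may assume that $(M_i,p_i)$ converges to a noncompact
Alexandrov space $(X,p)$ of nonnegative curvature. Minimal geodesics from $p$
to points tending to infinity subconverge to rays. So by the monotonicity of
comparison angles there is $r_0$ such that each point at distance $r_0$ from
$p$ lies within $r_0/4$ of $\gamma(r_0)$, for some ray $\gamma$ from $p$. Put
$\kappa_0=\kappa(r_0+2)$, fix $\ell>r_0+3+4/\kappa_0$, and define
$$
u=\ell-d\big(\cdot,M_i\setminus B(p_i,\ell)\big).
$$
For large $i$ we have $u(p_i)=0$ and $u>0$ on $\p B(p_i,r_0)$.

Along a geodesic in $B(p_i,r_0+1)$ the function $u$ has no interior local
maximum. Indeed, at such a point a shortest segment to
$M_i\setminus B(p_i,\ell)$ would be orthogonal to the geodesic. Its length
$\ell'$ is at least $\ell-r_0-1$. The second variation of its length, for a
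parallel field damped linearly to zero at the far end, is at most
$1/\ell'-\kappa_0/4<0$. This is impossible at a local maximum of $u$.

Let $x$ minimize the injectivity radius on the compact set
$Y=\{u\le0\}\cap\bar B(p_i,r_0)$, and suppose that $\inj(x)<1$. Since
$K\le1$, Klingenberg's lemma gives a geodesic loop at $x$ of length
$2\inj(x)$, whose midpoint $y$ is a nearest cut point of $x$. Along the loop
$u\le0$, so the loop stays in $Y$. Therefore $\inj(y)=\inj(x)$, and $x$ is a
nearest cut point of $y$. By Klingenberg's lemma again the loop is smooth at
$x$. Then $u$ attains a maximum along a closed geodesic in $B(p_i,r_0+1)$,
which we have excluded. As $p_i\in Y$, the claim follows.
\end{proof}

Let $\mathcal M(n,\delta)$ be the class of closed pointwise $\delta$-pinched
$n$-manifolds of diameter one. If $n$ is odd, we require in addition that
they be simply connected with finite $\pi_2$.

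\begin{corollary}\label{finite}
Let $n\ge3$ and $0<\delta'<\delta<1$.
\begin{enumerate}
\item $\mathcal M(n,\delta)$ contains only finitely many diffeomorphism
types.
\item Its members have volume at least $v(n,\delta)>0$.
\item It is totally bounded in the Lipschitz distance.
\item Its members form finitely many classes up to isometry and deformation
through pointwise $\delta'$-pinched metrics.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\frac12(\delta+\delta')$ in place of
$\delta'$. The metrics $\bar g$ satisfy $\delta_*\le K\le1$ and
(\ref{bounds}), and have bounded diameter. Their injectivity radii are
bounded below, by \cite{Kl} for even $n$ and by \cite{PT,FR} for odd $n$. So
they form a precompact family in the smooth Cheeger--Gromov topology. This
gives (1). By part (2) of the theorem, $T$ is bounded above and away from
zero. This gives (2), and also (3) since $\e$ is arbitrary. Finally, two
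metrics close enough in $C^2$ to the same limit of the family are joined by a
segment of pointwise $\delta'$-pinched metrics. Together with the flow itself
this gives (4).
\end{proof}

Rong's theorem, applied to $g(T)$, gives the following in all dimensions
$n\ge3$.

\begin{corollary}
The fundamental group of a closed pointwise $\delta$-pinched $n$-manifold has
a cyclic subgroup whose index is bounded in terms of $n$ and $\delta$.
\end{corollary}

Gribkov \cite{Gr} showed that Schur's theorem is not stable at the level of
the curvature, and Nikolaev \cite{Nik} obtained stability results under a
priori bounds on the geometry. For the metric itself no such bounds are
needed.

\begin{corollary}
For $n\ge3$ and $\e>0$ there is $\delta<1$ such that every closed simply
connected pointwise $\delta$-pinched $n$-manifold is $(1+\e)$-bi-Lipschitz to
a round sphere.
\end{corollary}

\begin{proof}
Consider a sequence of such manifolds with $\delta_i\to1$. They are
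eventually spheres by \cite{BW}, so $\pi_2=0$. Apply Theorem \ref{main} with
the constants $\frac12$, $\frac14$ and a number $\e'$ much smaller than $\e$.
As above, the metrics $\bar g_i$ subconverge smoothly. The invariant cones of
\cite{BW} contain $\I$ in their interiors and shrink to the ray through $\I$.
So the curvature operator of the limit is a positive multiple of $\I$ at each
point, and the limit is round by Schur's theorem. Now use part (2) of Theorem
\ref{main}.
\end{proof}

\section{Discussions}

Theorem \ref{main} is false for $n=2$, where pointwise pinching is no
restriction and long thin ellipsoids are counterexamples. For $n\ge3$ our
constant $\delta_*$ comes from compactness arguments and is not effective. We
do not know whether it can be chosen independently of $n$. Nor do we know
whether a closed pointwise $\delta$-pinched manifold carries some other metric
which is globally $\delta'$-pinched for each $\delta'<\delta$. Finally, the
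conjecture of Klingenberg and Sakai predicts a lower bound for
$\Vol/{\rm diam}^n$ among globally $\delta$-pinched metrics on a fixed closed
simply connected manifold. By Theorem \ref{main}, if it holds for all
$\delta$, then it also holds for pointwise pinched metrics.

\end{document}
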